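# Homological mirror symmetry for character varieties of closed curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove homological mirror symmetry for the smooth twisted $GL_n$ character variety of a closed curve, in every rank and every genus $g\ge2$. Its wrapped Fukaya category is equivalent to an explicit weight window in the category of coherent sheaves on the character stack. The main step is a theorem in microlocal sheaf theory which exhibits the Fukaya category as a quotient of the automorphic category of Betti geometric Langlands. We describe the kernel by Eisenstein series and then apply the geometric Langlands equivalence.

## 1. Introduction

### 1.1. Results

Let $C$ be a smooth projective complex curve of genus $g\ge 2$, with canonical bundle $\omega$. Let $n\ge2$ and $d$ be coprime. The twisted character variety
$$M=\Big\{(A_i,B_i)\in GL_n^{2g}:\ \prod_i[A_i,B_i]=e^{2\pi i d/n}\Big\}\Big/PGL_n$$
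is smooth and affine, of dimension $2n^2(g-1)+2$. Nonabelian Hodge theory identifies it with the moduli space of stable Higgs bundles of rank $n$ and degree $d$. Hitchin's Kähler potential makes it a Weinstein manifold (§4.2). Let $\mathcal W(M)$ be its split-closed derived wrapped Fukaya category over $\mathbb C$.

Following Hausel–Thaddeus [HT] and Kapustin–Witten [KW], the mirror should be the untwisted character variety, with a B-field determined by $d$. That variety is singular, so it has to be resolved. Let
$$\iota:\ \mathcal L=\Big\{\prod_i[A_i,B_i]=1\Big\}\Big/GL_n\ \hookrightarrow\ \mathcal V=GL_n^{2g}/GL_n$$
be the classical character stack. It is a local complete intersection [Si, §11]. Put $R=\Gamma(\mathcal L,\mathcal O)$, so that $\operatorname{Spec}R$ is the character variety.

**Definition.** For $w\in\mathbb Z$, let $\mathbb T_w\subset D^b\mathrm{Coh}(\mathcal L)$ be the full subcategory of complexes $\mathcal E$ with the following properties.

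1. Scalar matrices act on $\mathcal E$ with weight $w$.
2. The singular support of $\mathcal E$ is nilpotent in the sense of [AG].
3. At every local system $\sigma'\oplus\sigma''$ with summands of ranks $a$ and $b=n-a$, the group $\mathbb G_m$ scaling $\sigma'$ acts on the derived fibre of $\iota_*\mathcal E$ with weights in
$$\Big[\frac{aw}{n}-gab,\ \frac{aw}{n}+gab\Big].$$

These are the weight conditions that define the quasi-BPS categories of Pădurariu–Toda [PT1]. They go back to the noncommutative resolutions of Špenko–Van den Bergh [SV].

**Theorem A.** *There is an equivalence $\mathcal W(M)\simeq\mathbb T_d$.*

The following corollary says that this category is a twisted categorical resolution of $\operatorname{Spec}R$.

**Corollary.** *The category $\mathbb T_d$ is smooth and Calabi–Yau. The category $\mathcal W(M)$ is $R$-linear, and each wrapped Floer group $HW^i(L_0,L_1)$ is a finitely generated $R$-module. If $f\in R$ vanishes on all reducible local systems, then inverting $f$ turns $\mathcal W(M)$ into the derived category of coherent sheaves on $\operatorname{Spec}R[f^{-1}]$, twisted by the $d$-th power of the gerbe $\mathcal L\to\operatorname{Spec}R$.*

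Let $\mathrm{Bun}$ be the stack of bundles of rank $n$ and degree $d$. Let $\pi:\mathrm{Bun}\to\mathcal B$ be its rigidification by scalar automorphisms. Write $\mathcal N$ for the cone of nilpotent Higgs bundles, and $\mathcal N^s\subset M$ for its stable part, which is the skeleton of $M$. The next theorem is the main step, and it does not use the Langlands equivalence.

**Theorem B.** *The microlocalization functor*
$$\operatorname{res}:\ \mathrm{Sh}_{\mathcal N}(\mathcal B)\longrightarrow\mu\mathrm{sh}(\mathcal N^s)\simeq\operatorname{Ind}\big(\mathcal W(M)^{\mathrm{op}}\big)$$
*has a fully faithful left adjoint $\ell$. In particular, its target is the quotient of $\mathrm{Sh}_{\mathcal N}(\mathcal B)$ by the sheaves microsupported on unstable Higgs bundles.*

Theorem B follows from a general result on cotangent bundles of quotient stacks, Theorem 3.1. Theorem A also uses the geometric Langlands equivalence [GLC], in the form stated in §7.1.

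### 1.2. Previous results

Beimler and Olsen [BO] found Weinstein handle presentations of the ten Painlevé character varieties, and suggested a connection with the Betti Langlands conjecture of Ben-Zvi–Nadler [BN]. Beimler, Hu, Olsen and Shende [BHOS] then proved homological mirror symmetry for these surfaces.

In higher dimension, mirror theorems are known for multiplicative hypertoric varieties [GMW], for affine Toda systems [JY], and for full rank sink-recurrent cluster varieties [HS1]. The last class includes braid varieties and rank two Fock–Goncharov spaces of surfaces with marked boundary. None of these results covers a closed curve with $g,n\ge2$, and to my knowledge no case of Theorem A was known.

The functor $\operatorname{res}$ was studied in [Sh, NS2]. The introduction of [BHOS] records that it was not known how to derive mirror symmetry from geometric Langlands, even in the unramified case, and refers to [NS2, Question 1.3]. We carry out this derivation for unramified $GL_n$.

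Several earlier ideas are used or paralleled here. McGerty–Nevins [MN] prove a D-module counterpart of Theorem 3.1 by a different method. Full faithfulness of microlocalization in one wildly ramified setting is proved in [BBMY]. Our cut-offs are a form of the doubling construction of Guillermou [Gu], Nadler–Shende [NS1] and Kuo–Li [KL]. The idea that Harder–Narasimhan strata are Langlands dual to weight windows appears in the conjectures of [PT2]; see also [BPT].

### 1.3. Conventions

Categories are stable $\infty$-categories over $k=\mathbb C$, and functors are derived. Sheaves are complexes with no finiteness or boundedness condition. We use the results of [KS] and [GS] in this setting, as is standard; see [RS, NS1]. Real and complex cotangent bundles are identified by taking real parts.

## 2. Representing microsheaves by sheaves

Let $Y$ be a manifold and $\Lambda\subset T^*Y$ a closed conic set. Put $X=Y\times\mathbb R$, with cotangent coordinates $(t,\tau)$ on the second factor, and let
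$$J=\{\tau>0\}/\mathbb R_{>0}=T^*Y\times\mathbb R\ \subset\ S^*X .$$
We identify $T^*Y$ with $T^*Y\times\{0\}\subset J$. For $A\in\mathrm{Sh}(X)$, write $ss(A)\subset S^*X$ for its microsupport at infinity. For $F\in\mathrm{Sh}(Y)$ put $\widehat F=F\boxtimes k_{\{0\}}$. Then $ss(\widehat F)\cap J=SS(F)$.

For $U\subset J$ open, let $\mathcal P(U)$ be the quotient of $\mathrm{Sh}(X)$ by the sheaves $T$ with $ss(T)\cap U=\emptyset$. Let $\mathcal P_\Lambda(U)$ be its full subcategory of objects with $ss(A)\cap U\subset\Lambda$. By definition, $\mu\mathrm{sh}_\Lambda$ is the sheafification of $\mathcal P_\Lambda$. It is a sheaf of categories supported on $\Lambda$.

We use the following standard fact, which is checked on stalks by [KS, 4.4.7, 6.1.2, 6.6.2].

**(2.1)** If $Y'\to Y$ is a submersion and $\Lambda'=Y'\times_Y\Lambda\subset T^*Y'$, then $\mu\mathrm{sh}_{\Lambda'}$ is the pullback of $\mu\mathrm{sh}_\Lambda$ along $\Lambda'\to\Lambda$.

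Throughout §§2–3, $p$ denotes projection to $X$.

**Lemma 2.1.** *Let $I$ be an open interval with cotangent coordinates $(r,\varrho)$, and let $O\subset S^*X$ be open. Suppose that $\mathbf A\in\mathrm{Sh}(I\times X)$ has $\varrho\ge0$ at every point of its microsupport lying over $O$. Then for $r_0<r_1$ in $I$,*
$$ss\big(p_!\mathbf A_{[r_0,r_1)\times X}\big)\cap O=\emptyset .$$

*Proof.* The sheaf $k_{[r_0,r_1)}$ has $\varrho\ge0$. By [KS, 6.4.5], the sheaf $\mathbf A'=\mathbf A_{[r_0,r_1)\times X}$ therefore satisfies the same hypothesis as $\mathbf A$.

Let $\psi$ be a smooth function with $\psi(x)=0$ and $d\psi(x)\in O$. Proper base change gives
$$(\Gamma_{\psi\ge0}\,p_!\mathbf A')_x=\Gamma\big(I,(\Gamma_{\psi\ge0}\mathbf A')|_{I\times\{x\}}\big).$$
The sheaf on the right is obtained by microlocalizing $\mathbf A'$ along $\{\psi=0\}$ and restricting to the line $I\times\{d\psi(x)\}$. Both operations preserve the inequality $\varrho\ge0$, by [KS, 6.4.1, 6.4.4]. A compactly supported sheaf on $I$ with $\varrho\ge0$ has no cohomology, by the microlocal Morse lemma [KS, 5.4.17]. ∎

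Let $H\ge0$ be a compactly supported smooth function on $J$. The homogeneous function $\tau H$, extended by zero, generates a contact flow $\phi^H_s$ on $S^*X$. Where $H$ is locally equal to $1$, this flow is translation in $t$. By [GKS], it is quantized by autoequivalences $\Phi^H_s$ of $\mathrm{Sh}(X)$ with $ss(\Phi^H_sA)=\phi^H_s\,ss(A)$.

**Lemma 2.2.** *For $s>0$ there is a triangle of exact functors $\mathsf D^H_s\to\mathrm{id}\to\Phi^H_s$ with the following properties.*

*(a) The sheaf $\mathsf D^H_sA$ has compact support, and*
$$ss(\mathsf D^H_sA)\subset\operatorname{supp}H\cap\big(ss(A)\cup\phi^H_s\,ss(A)\big).$$

*(b) If $ss(T)\cap\operatorname{supp}H=\emptyset$, then $\mathsf D^H_sT=0$, and $\operatorname{Hom}(\mathsf D^H_sA,T)=0$ for all $A$.*

*Proof.* The sheaves $\Phi^H_rA$ form a sheaf $\mathbf A$ on $\mathbb R\times X$, on whose microsupport $\varrho=-\tau H\le0$. Hence $p_!\mathbf A_{(0,s]\times X}=0$, as one checks on stalks. So $\mathsf D^H_sA:=p_!\mathbf A_{[0,s)\times X}$ fits into the stated triangle.

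Away from $\operatorname{supp}H$ we have $\varrho=0$. Lemma 2.1 and the triangle then give the estimate in (a). Outside the projection of $\operatorname{supp}H$ to $X$, the family $\mathbf A$ is constant, so $\mathsf D^H_sA$ vanishes there.

In (b), the family $\Phi^H_rT$ is constant, so $T\to\Phi^H_sT$ is invertible. By naturality, the isomorphism it induces on $\operatorname{Hom}(A,-)$ is the composite
$$\operatorname{Hom}(A,T)\xrightarrow{\ \sim\ }\operatorname{Hom}(\Phi^H_sA,\Phi^H_sT)\longrightarrow\operatorname{Hom}(A,\Phi^H_sT).$$
So the second arrow is invertible, which proves (b). ∎

For compact $Z\subset\Lambda$ put $\mathcal P_\Lambda(Z)=\operatorname{colim}_{U\supset Z}\mathcal P_\Lambda(U)$.

**Proposition 2.3.** *The functor $\mathcal P_\Lambda(Z)\to\Gamma(Z,\mu\mathrm{sh}_\Lambda)$ is an equivalence.*

*Proof.* It suffices to show that, for compact $Z_1,Z_2\subset\Lambda$, restriction gives an equivalence
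$$\mathcal P_\Lambda(Z_1\cup Z_2)\simeq\mathcal P_\Lambda(Z_1)\times_{\mathcal P_\Lambda(Z_1\cap Z_2)}\mathcal P_\Lambda(Z_2).\tag{2.2}$$
Indeed, by [Lu, 7.3.4.9] the categories $\mathcal P_\Lambda(Z)$ are then the sections over compact sets of a sheaf on $\Lambda$. This sheaf maps to $\mu\mathrm{sh}_\Lambda$ by an equivalence on stalks, which suffices because $\Lambda$ has finite covering dimension.

Choose open sets $U_i\supset Z_i$ for $i=1,2$, and put $U_0=U_1\cap U_2$. Choose $H_i:J\to[0,1]$ compactly supported in $U_i$ and equal to $1$ near $Z_i$. Put $H_0=H_1H_2$, and define
$$\Psi_0=\Phi_s^{H_0},\qquad \Psi_i=\Phi_s^{H_i-H_0}\Psi_0\ \ (i=1,2),\qquad \mathsf D_i=\operatorname{fib}(\mathrm{id}\to\Psi_i)\ \ (i=0,1,2).$$
By Lemma 2.2(b), $\mathsf D_i$ descends to a functor $\mathcal P(U_i)\to\mathrm{Sh}(X)$.

For small $s$ there are neighbourhoods $U_i'\subset U_i$ of $Z_i$ with the following two properties.

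* The map $\mathsf D_0\to\mathsf D_2$ is invertible on $U_1'$, and $\mathsf D_0\to\mathsf D_1$ is invertible on $U_2'$. For instance, the first cone is $\mathsf D_s^{H_2-H_0}\Psi_0$, and $H_2-H_0$ vanishes near $Z_1$.
* For $A_i\in\mathcal P_\Lambda(U_i)$, the map $\mathsf D_iA_i\to A_i$ is invertible on $U_i'$. To see this, let $\psi_i=\phi_s^{H_i-H_0}\phi_s^{H_0}$. Its velocity at $s=0$ is $\partial_t$ near $Z_i$. Thus $t=-s+O(s^2)$ on $\psi_i^{-1}(Z_i)$. This set therefore lies in $U_i\setminus\Lambda$, where $A_i$ has no microsupport.

Given an object $(A_1,A_2)$ of $\mathcal P_\Lambda(U_1)\times_{\mathcal P_\Lambda(U_0)}\mathcal P_\Lambda(U_2)$, with common restriction $A_0$, form the pushout
$$\mathsf G(A_1,A_2)=\mathsf D_1A_1\sqcup_{\mathsf D_0A_0}\mathsf D_2A_2\ \in\ \mathrm{Sh}(X).$$
On $U_i'$, both maps $\mathsf G\leftarrow\mathsf D_iA_i\to A_i$ are invertible. On $U_1'\cap U_2'$, both resulting identifications are the natural map $\mathsf G\to A_0$ out of the pushout. Conversely, if the $A_i$ are restrictions of $A\in\mathcal P_\Lambda(U_1\cup U_2)$, then the natural map $\mathsf G\to A$ is invertible on $U_1'\cup U_2'$.

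These isomorphisms are compatible, since all are induced by the maps $\mathsf D_i\to\mathrm{id}$. So $\mathsf G$ is inverse to restriction after shrinking $U_i$ to $U_i'$. Passing to the filtered colimit proves (2.2). ∎

## 3. Microlocalization to a stable locus

Let a connected complex reductive group $G$ act smoothly on a manifold $Y$. Let $\mu:T^*Y\to\mathfrak g^*$ be the moment map of the underlying real group, so $\mu_v(y,\xi)=\xi(v\cdot y)$. Let $\Lambda\subset T^*Y$ be closed and conic, let $\Omega\subset T^*Y$ be open and invariant, and put $\Lambda^s=\Lambda\cap\Omega$. Assume:

**(Q1)** $\Lambda=\mu^{-1}(0)\cap h^{-1}(0)$, where $h$ is a continuous $G$-invariant map from $T^*Y$ to a vector space.

**(Q2)** $G$ acts freely and properly on $\Omega$, and $\Lambda^s/G$ is compact.

By (2.1), the sheaf $\mu\mathrm{sh}_\Lambda|_{\Lambda^s}$ descends to $\Lambda^s/G$. Write $\mu\mathrm{sh}(\Lambda^s/G)$ for its global sections there.

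**Theorem 3.1.** *The functor $\mathrm{Sh}_\Lambda(Y/G)\to\mu\mathrm{sh}(\Lambda^s/G)$ has a fully faithful left adjoint.*

The left adjoint is built by cutting off a microsheaf near a compact slice and averaging over the noncompact directions of $G$. Properness ensures that averaging changes nothing near the slice. The invariant $h$ controls the microsupport that averaging creates outside $\Omega$.

Write $G=\exp(\mathfrak p)K$, with $K$ maximal compact and $\mathfrak p=i\mathfrak k$, and give $\mathfrak p$ a $K$-invariant Euclidean norm. Choose a reduction $S\subset\Omega$ of the principal bundle $\Omega\to\Omega/G$ to $K$. Then $(v,x)\mapsto e^vx$ is a diffeomorphism $\mathfrak p\times S\to\Omega$. Write $v(x)$ for the $\mathfrak p$-coordinate of $x\in\Omega$, and put $\rho(x)=|v(x)|$. The function $\rho$ is $K$-invariant.

The sets $Z_c=\Lambda^s\cap\{\rho\le c\}$ are compact. Put $Z=Z_0$. Since $\Lambda^s=\mathfrak p\times Z$ and $\mu\mathrm{sh}_\Lambda$ is constant along $\mathfrak p$, Proposition 2.3 gives
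$$\mu\mathrm{sh}_\Lambda(\Lambda^s)=\mathcal P_\Lambda(Z).$$

**Proposition 3.2.** *Let $U\subset\Omega\times\mathbb R$ be a neighbourhood of $Z$, and let $A\in\mathrm{Sh}(X)$ satisfy $ss(A)\cap U\subset\Lambda$. There are $W\in\mathrm{Sh}(X)$, $F\in\mathrm{Sh}_\Lambda(Y)$ and maps $A\leftarrow W\to\widehat F$ such that:*

*(i) both maps are microlocal isomorphisms near $Z$;*

*(ii) $\operatorname{Hom}(W,T)=0$ whenever $ss(T)\cap U=\emptyset$;*

*(iii) $\operatorname{Hom}(F,F')\to\operatorname{Hom}(W,\widehat{F'})$ is invertible for all $F'\in\mathrm{Sh}_\Lambda(Y)$.*

*Proof.* **Step 1: cutting off.** Choose $\epsilon>0$ with $Z_{2\epsilon}\subset U$. Let $\chi$ be a smooth function equal to $1$ on $[0,\epsilon]$ and to $0$ on $[2\epsilon,\infty)$, with $\chi'<0$ in between. Let $\beta\ge0$ be compactly supported in $U$ and equal to $1$ near $Z_{2\epsilon}$. Put
$$H=\beta\,\chi(\rho),\qquad W=\mathsf D^H_sA,$$
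with $s>0$ small. Lemma 2.2 gives (ii), and shows that $ss(W)$ lies in the compact set
$$\Sigma=Z_{2\epsilon}\cup\phi^H_s(Z_{2\epsilon}).$$
The map $W\to A$ is invertible near $Z$, because $\phi^H_{-s}(Z)=Z\times\{-s\}$ lies in $U\setminus\Lambda$.

We claim that, for small $s$ and a small neighbourhood $O$ of $Z$ in $T^*Y$, the following hold.

**(3.1)** At every point of $\Sigma$, the functional $\mu$ vanishes on $\mathfrak k$.

**(3.2)** $\Sigma\cap\{\mu=0\}\subset\Lambda^s\times\{0,s\}$.

**(3.3)** If $x'\in O$, $v\in\mathfrak p$ and $(e^vx',t)\in\Sigma$, then either $\mu(e^vx')=0$, or else $|v|>\epsilon/2$ and $\mu_v(e^vx')>0$.

For small $s$, trajectories starting on $Z_{2\epsilon}$ stay where $\beta=1$. A point $x$ with $\rho(x)\le\epsilon$ moves to $(x,s)$. A point with $\rho(x)=2\epsilon$ is fixed. Any other $x\in Z_{2\epsilon}$ moves to a point over $\varphi_u(x)$, where $\varphi$ is the Hamiltonian flow of $-\rho$ and $u=-s\chi'(\rho(x))>0$. Since $\rho$ is $K$-invariant, (3.1) follows.

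The derivative of $\mu_v(\varphi_u x)$ at $u=0$ is the derivative of $\rho$ at $x$ along the action of $v$. For $v=v(x)$ it equals $\rho(x)$. By compactness there is $\delta\in(0,\epsilon/2)$ such that $\mu_v(\varphi_ux)>0$ whenever
$$x\in\Lambda^s,\qquad \epsilon\le\rho(x)\le2\epsilon,\qquad 0<u\le\delta,\qquad |v-v(x)|\le\delta .$$
This proves (3.2). Finally, by properness, an equality $e^vx'=\varphi_u(x)$ forces $|v-v(x)|\le\delta$ once $u$ is small and $x'$ is close to $Z$. This proves (3.3).

**Step 2: averaging.** Let $m=\dim\mathfrak p$, and define $\alpha:\mathfrak p\times X\to X$ by $\alpha(v,y,t)=(e^vy,t)$. Put
$$V=p_!\,\alpha^*W[m].$$
Let $\mathbb S\subset\mathfrak p$ be the unit sphere and $\kappa:[0,\infty)\times\mathbb S\to\mathfrak p$ the polar coordinate map. An orientation of $\mathfrak p$ gives a triangle
$$k_{\{0\}}\to k_{\mathfrak p}[m]\to\kappa_*k[m].\tag{3.4}$$
Tensoring with $\alpha^*W$ and applying $p_!$ gives a map $W\to V$.

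Suppose that $\mu=0$ on $SS(T)$. Then $\alpha^*T\simeq p^*T$ by [KS, 5.4.5]. Since $\alpha$ is a trivial bundle with contractible fibres, the map $W\to V$ induces an isomorphism
$$\operatorname{Hom}(V,T)=\operatorname{Hom}(\alpha^*W,p^*T)=\operatorname{Hom}(\alpha^*W,\alpha^*T)=\operatorname{Hom}(W,T).\tag{3.5}$$

**Step 3: the map $W\to V$ is invertible near $Z$.** Pull $W$ back by the submersion
$$\mathbb R\times\mathbb S\times X\to X,\qquad(r,\theta,y,t)\mapsto(e^{r\theta}y,t),$$
and push forward along $\mathbb S$. Call the result $\mathbf W\in\mathrm{Sh}(\mathbb R\times X)$. By (3.4), the cone of $W\to V$ is
$$\operatorname*{colim}_{r_1\to\infty}\ p_!\mathbf W_{[0,r_1)\times X}[m].$$

Consider a point of $SS(\mathbf W)$ over $(x',t)\in O\times\mathbb R$, normalized by $\tau=1$. By [KS, 5.4.4, 5.4.5], it has $\varrho=\mu_\theta(e^{r\theta}x')$ for some $\theta$ with $(e^{r\theta}x',t)\in\Sigma$. By (3.3), $\varrho\ge0$ whenever $r>-\epsilon/2$. Lemma 2.1 shows that the cone has no microsupport in $O\times\mathbb R$.

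**Step 4: the microsupport of $V$.** We show that
$$ss(V)\cap J\subset\Lambda\times\{0,s\}.\tag{3.6}$$
We use Tamarkin's estimate for non-proper direct images [GS, Theorem 1.16]. It says that a point of $SS(p_!\alpha^*W)$ is the limit of the $T^*X$-components of a sequence in $SS(\alpha^*W)$ whose $\mathfrak p^*$-components tend to zero.

Let $(x,t)\in ss(V)\cap J$. The estimate gives $v_j\in\mathfrak p$ and $(x_j,t_j)\to(x,t)$ such that $(e^{v_j}x_j,t_j)\in\Sigma$, and such that the following functionals of $w\in\mathfrak p$ tend to zero:
$$\Big\langle\mu(e^{v_j}x_j),\ \frac{e^{\operatorname{ad}v_j}-1}{\operatorname{ad}v_j}\,w\Big\rangle=\Big\langle\mu(e^{v_j}x_j),\ \frac{\sinh\operatorname{ad}v_j}{\operatorname{ad}v_j}\,w\Big\rangle .$$
The equality uses (3.1). The operator on the right is symmetric on $\mathfrak p$, with all eigenvalues at least $1$. Therefore $\mu(e^{v_j}x_j)\to0$.

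By compactness of $\Sigma$ and (3.2), a subsequence of $(e^{v_j}x_j,t_j)$ converges to a point of $\Lambda^s\times\{0,s\}$. Hence $t\in\{0,s\}$. Moreover, every continuous $G$-invariant function vanishing on $\Lambda^s$ vanishes at $x$. In particular $h(x)=0$ and $Q(\mu(x))=0$, where $Q$ is a $G$-invariant real quadratic form on $\mathfrak g^*$ that is definite on $\mathfrak k^\perp$.

To prove (3.6), it remains to see that $\mu(x)\in\mathfrak k^\perp$. By (3.1), the pullback of $W$ under the action map $K\times X\to X$ is locally constant along $K$. The maps $\alpha$ and $p$ are $K$-equivariant, so by base change the same holds for $V$. Thus $\mu|_{\mathfrak k}=0$ on $SS(V)$, and (3.6) follows from (Q1).

**Step 5: restricting to $t=0$.** The same estimate gives $\tau\ge0$ on $SS(V)$. By (3.6), $V$ is therefore constant in $t$ on $\{t<0\}$ and on $\{0<t<s\}$. Its support is bounded in $t$, so it vanishes on $\{t<0\}$.

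Put $F=V|_{t=0}$. On $\{t<s\}$, the fibre of $V\to\widehat F$ has the form $F_1\boxtimes k_{(0,s)}$, which has $\tau\le0$ there. So $V\to\widehat F$ is invertible on $J\cap\{t<s\}$. By (3.6), $SS(F)\subset\Lambda$. Together with Step 3, this proves (i).

Finally, $\operatorname{Hom}(F,F')=\operatorname{Hom}(V,\widehat{F'})$ by adjunction, so (3.5) gives (iii). ∎

*Proof of Theorem 3.1.* First consider the non-equivariant functor
$$\operatorname{res}_Y:\mathrm{Sh}_\Lambda(Y)\to\mathcal P_\Lambda(Z).$$
It is essentially surjective by (i).

We show that the induced functor on $\mathrm{Sh}_\Lambda(Y)/\ker\operatorname{res}_Y$ is full. A morphism $f:\operatorname{res}_YF_1\to\operatorname{res}_YF_2$ is defined in $\mathcal P(U)$ for some $U$. Apply Proposition 3.2 to $A=\widehat F_1$. By (ii), $f$ lifts to a map of sheaves $W\to\widehat F_2$. By (iii), we obtain a roof $F_1\leftarrow F\to F_2$. By (i), its left arrow becomes invertible under $\operatorname{res}_Y$, and the roof represents $f$.

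A full exact functor that kills no nonzero object is faithful. So $\operatorname{res}_Y$ is a Verdier quotient. Its kernel consists of the sheaves with no microsupport in $\Omega$. By (i)–(iii), every object of the quotient is represented by an object of the left orthogonal ${}^\perp\ker\operatorname{res}_Y$. Hence $\operatorname{res}_Y$ has a fully faithful left adjoint, with image ${}^\perp\ker\operatorname{res}_Y$.

The equivariant functor is the limit of the corresponding functors for the simplicial manifold $G^\bullet\times Y$. In degree $j$, the functor is obtained from $\operatorname{res}_Y$ by taking local systems on $G^j$ valued in its source and target. So it has a fully faithful left adjoint. The image consists of the objects whose restriction to every slice $\{\gamma\}\times Y$ lies in ${}^\perp\ker\operatorname{res}_Y$.

Since $G$ preserves $\ker\operatorname{res}_Y$, all simplicial maps preserve these images. The adjunctions therefore pass to the limit, with invertible unit. ∎

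## 4. Proof of Theorem B

### 4.1. The left adjoint

Let $\mathcal U\subset\mathcal B$ be a quasi-compact open substack containing every bundle that underlies a stable Higgs bundle. Choose a reduced divisor $\Delta\subset C$ so large that
$$\operatorname{Hom}(E_1,E_2(-\Delta))=0\qquad\text{for all }E_1,E_2\in\mathcal U,\tag{4.1}$$
where $\operatorname{Hom}$ means ordinary bundle maps. Let $Y$ parametrize bundles in $\mathcal U$ with a trivialization over $\Delta$. By (4.1), it is a smooth algebraic space.

It is also separated. Consider a generic isomorphism between two framed families over a discrete valuation ring. If it had a pole, its leading term would be a nonzero map between the special fibres vanishing on $\Delta$, contradicting (4.1). So it extends, as does its inverse.

Thus $Y$ is a complex manifold, and $\mathcal U=Y/G$ for $G=GL_n^\Delta/\mathbb G_m$. The cotangent fibre of $Y$ at $E$ is $H^0(\operatorname{End}E\otimes\omega(\Delta))$, and $\mu$ records the residues along $\Delta$. Let $h$ record the coefficients of the characteristic polynomial. Then $\Lambda=\mu^{-1}(0)\cap h^{-1}(0)$ is the pullback of $\mathcal N$, so (Q1) holds.

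Let $\Omega$ be the locus of stable $\omega(\Delta)$-twisted Higgs bundles. It is a principal $G$-bundle over an open subset of their quasi-projective moduli space [Ni]. Moreover $\Lambda^s/G=\mathcal N^s$ is compact, because the Hitchin map is proper [Ni]. So (Q2) holds. By Theorem 3.1, the functor $\mathrm{Sh}_{\mathcal N}(\mathcal U)\to\mu\mathrm{sh}(\mathcal N^s)$ has a fully faithful left adjoint. It preserves colimits, being the quotient by a subcategory closed under colimits.

Now exhaust $\mathcal B$ by such opens $\mathcal U_1\subset\mathcal U_2\subset\cdots$, with left adjoints $\ell_i$. Adjunction gives maps $\ell_iA\to(\ell_{i+1}A)|_{\mathcal U_i}$ that microlocalize to the identity of $A$. Define $\ell A\in\mathrm{Sh}_{\mathcal N}(\mathcal B)$ by
$$(\ell A)|_{\mathcal U_i}=\operatorname*{colim}_{j\ge i}\ (\ell_jA)|_{\mathcal U_i}.$$
Then $\operatorname{res}\ell A=A$. The diagonal is cofinal among pairs $i\le j$, so
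$$\operatorname{Hom}(\ell A,F)=\lim_{i\le j}\operatorname{Hom}\big((\ell_jA)|_{\mathcal U_i},F|_{\mathcal U_i}\big)=\lim_i\operatorname{Hom}(\ell_iA,F|_{\mathcal U_i})=\operatorname{Hom}(A,\operatorname{res}F).$$
Thus $\ell$ is a fully faithful left adjoint.

### 4.2. The Fukaya category

This comparison is known [Sh, NS2]; we recall it to fix the structures.

The function $\|\phi\|^2$, the squared $L^2$ norm of the Higgs field, is a proper Morse–Bott Kähler potential for the complex structure of the character variety $M$ [Hi]. After normalization, its Liouville form $\lambda$ is the real part of the tautological form on Higgs bundles. Its Liouville flow is $\phi\mapsto e^t\phi$, so its skeleton is $\mathcal N^s$. We always use this Weinstein structure. It is exact symplectomorphic to the completed structure from an affine embedding [CE, §11]; on independence of the primitive, see [HS2].

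Microsheaves on a Weinstein manifold are defined as follows [NS1]. One embeds the manifold in a cosphere bundle so that a contact form restricts to $\lambda$. One then thickens the skeleton along a Lagrangian subbundle of the symplectic normal bundle, and restricts microsheaves from the thickening to the skeleton. The result depends only on the induced stable polarization.

By [GPS, Theorem 1.4], for a real analytic, stably polarized Weinstein manifold with subanalytic skeleton, the resulting category is $\operatorname{Ind}(\mathcal W^{\mathrm{op}})$. It has a compact generator, since finitely many cocores generate $\mathcal W$.

In our case, let $\widetilde M=\mu^{-1}(0)\cap\Omega$, a principal $G$-bundle over $M$. The manifold $Y'=(Y\times\widetilde M)/G$ is smooth over $\mathcal B$. The stable Higgs bundles pull back to the coisotropic submanifold
$$(\widetilde M\times\widetilde M)/G\subset T^*Y'.$$
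Its symplectic reduction is the first projection to $M$, and the canonical form restricts to the pullback of $\lambda$.

The diagonal is a section of this projection. It embeds $M$ in $T^*Y'\subset S^*(Y'\times\mathbb R)$ as required. Near $M$, the pullback of $\mathcal N$ is the thickening of $\mathcal N^s$ along the fibres of the projection. By (2.1), the resulting category is the category $\mu\mathrm{sh}(\mathcal N^s)$ of §4.1.

The stable polarization is the tangent complex of $\mathcal B$. We use it for the gradings and orientations in $\mathcal W(M)$. This proves Theorem B. ∎

## 5. The kernel and Eisenstein series

Let $\mathcal K\subset\mathrm{Sh}_{\mathcal N}(\mathrm{Bun})$ consist of the sheaves whose microsupport contains no stable Higgs bundle.

Fix $n=a+b$ with $a,b>0$. Let $P\subset GL_n$ be the stabilizer of $\mathbb C^a$, with Levi subgroup $L=GL_a\times GL_b$. For $e\in\mathbb Z$, let $\mathrm{Bun}_P$ parametrize exact sequences of bundles $0\to E'\to E\to E''\to0$, with $E\in\mathrm{Bun}$ and $E'$ of rank $a$ and degree $e$. The maps
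$$\mathrm{Bun}_L\xleftarrow{\ q\ }\mathrm{Bun}_P\xrightarrow{\ p\ }\mathrm{Bun}$$
define $\mathrm{Eis}_{a,e}=p_!q^*$ and its right adjoint $\mathrm{CT}_{a,e}=q_*p^!$. Call $(a,e)$ *destabilizing* if $e/a>d/n$.

**Proposition 5.1.**

*(a) If $(a,e)$ is destabilizing, then $SS(\mathrm{Eis}_{a,e}B)$ contains no stable Higgs bundle, for any sheaf $B$.*

*(b) On $\mathrm{Sh}_{\mathcal N}(\mathrm{Bun})$, the functor $\mathrm{CT}_{a,e}$ preserves nilpotent microsupport, constructibility and colimits.*

*(c) If $0\ne F\in\mathcal K$, then $\mathrm{CT}_{a,e}F\ne0$ for some destabilizing $(a,e)$.*

For (b) and (c) we compute the microstalks of a constant term. Work over a quasi-compact open subset of $\mathrm{Bun}_L$, and trivialize all bundles along a large divisor $\Delta$ as in §4.1. This gives manifolds $Y_L\xleftarrow{q}Y_P\xrightarrow{p}Y$, smooth over the three stacks. The map $Y_P\to\mathrm{Bun}_P\times_{\mathrm{Bun}_L}Y_L$ is a torsor under a unipotent group. So, up to a shift which we ignore, $\mathrm{CT}_{a,e}$ is computed by $q_*p^!$ on these manifolds.

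Let $\mathbb C^*$ act by rescaling the first $a$ vectors of each trivialization. The map $Y_P\to Y_L$ is a vector bundle with fibre $\operatorname{Ext}^1(E'',E'(-\Delta))$, and we normalize the action to have weight $1$ on it. At a split point $y_0\in Y_L$, the tangent space
$$T_{y_0}Y=H^1(\operatorname{End}E\otimes\mathcal O(-\Delta))=V_0\oplus V_+\oplus V_-$$
has weights $0,1,-1$. The map $p$ is an immersion at $y_0$, with tangent space $V_0\oplus V_+$.

Averaging over $S^1$ gives equivariant holomorphic coordinates $(v_0,v_+,v_-)$ centred at $y_0$. We choose them so that $Y_P$ is locally $\{v_-=0\}$, with vector bundle coordinates $(v_0,v_+)$. A sheaf $F$ pulled back from $\mathrm{Bun}$ is locally constant along the flow $(v_0,e^tv_+,e^{-t}v_-)$.

**Lemma 5.2.** *Let $\psi$ be a smooth real function of $v_0$ with $\psi(0)=0$, and put $\Psi=\psi+|v_+|^2-|v_-|^2$. Then*
$$(\Gamma_{\psi\ge0}\,q_*p^!F)_0\simeq(\Gamma_{\{\psi\ge0,\ v_-=0\}}F)_0\simeq(\Gamma_{\Psi\ge0}F)_0 .$$

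*Proof.* Suppose that $O'\subset O$ are open, and that each flow line of $O$ spends a nonempty interval of time in $O'$. Then $\Gamma(O,F)=\Gamma(O',F)$. Indeed, consider the pairs $(x,t)$ such that the flow takes $x$, within $O$, to a point of $O'$ at time $t$. This space maps to both $O$ and $O'$ by submersions with interval fibres, and the two pullbacks of $F$ agree.

Applied to $p^!F$, this shows that a small ball in $V_+$ may be replaced by all of $V_+$. That gives the first isomorphism.

For the second, take a product of balls $Q=Q_0\times Q_+\times Q_-$ whose radii satisfy $\epsilon_-^2>\epsilon_+^2+\sup_{Q_0}\psi$. Such products form a neighbourhood basis. Put
$$O=Q\cap\big(\{\psi<0\}\cup\{v_-\ne0\}\big),\qquad O'=Q\cap\{\Psi<0\}.$$
The function $\Psi$ is nondecreasing along the flow. Follow a flow line of $O$ backwards. If $v_-\ne0$, then $|v_-|$ approaches $\epsilon_-$. If $v_-=0$, then $\Psi$ approaches $\psi<0$. In both cases the line enters $O'$. So $\Gamma(O,F)=\Gamma(O',F)$, which gives the second isomorphism. ∎

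*Proof of Proposition 5.1.* (a) Use Laumon's compactification of $\mathrm{Bun}_P$, in which $E'$ is any subsheaf of $E$ of rank $a$ and degree $e$. The extended map $\bar p$ is proper, and the extended map $\bar q$ to $\mathrm{Bun}_a\times\mathrm{Coh}_b$ is smooth. We have $\mathrm{Eis}_{a,e}B=\bar p_!\bar q^*B'$, where $B'$ is the extension of $B$ by zero.

By [KS, 5.4.4, 5.4.5], a covector $\phi$ in its microsupport annihilates the image of $\operatorname{Ext}^1(E/E',E')\to\operatorname{Ext}^1(E,E)$, for some such $E'$. By Serre duality, $\phi$ preserves $E'$. So $(E,\phi)$ is unstable.

(b) By Lemma 5.2, if $(\phi',\phi'')\in SS(\mathrm{CT}_{a,e}F)$ then $\phi'\oplus\phi''\in SS(F)$. So nilpotence is preserved.

Taking $\psi=0$ shows that $\mathrm{CT}_{a,e}F=(p^!F)|_{Y_L}$, so constructibility is preserved. All objects of $\mathrm{Sh}_{\mathcal N}(Y)$ are locally constant on the strata of one stratification. For such sheaves the stalks of $p^!F$ are finite limits of stalks of $F$, so they commute with colimits.

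(c) The cone $\mathcal N$ is Lagrangian [La]. Hence $SS(F)$ is a union of irreducible components of $\mathcal N$ [KS, 6.5.4, 8.5.5].

To an unstable Higgs bundle attach the slope and rank of its maximal destabilizing Higgs subbundle. Order these pairs lexicographically, and let $(e/a,a)$ be the minimum on $SS(F)$. Let $\mathcal O$ be the open substack of Higgs bundles having no invariant subsheaf with a larger pair. Let $\mathcal S\subset\mathcal O$ be the locus where the pair equals $(e/a,a)$. Then $SS(F)\cap\mathcal O$ is nonempty and lies in $\mathcal S$.

On $\mathcal S$ there are no nonzero Higgs maps from the maximal destabilizing subbundle $E'$ to the quotient $E''$. This has two consequences.

* The relative Quot scheme of invariant subsheaves of type $(a,e)$ is proper, injective and unramified over $\mathcal O$. So it is a closed substack, which we identify with $\mathcal S$.
* By Serre duality, $\operatorname{Ext}^2_{\mathrm{Higgs}}(E'',E')=0$. So the map $\operatorname{gr}$, from $\mathcal S$ to the stack of pairs of Higgs bundles, is a vector bundle stack over its open image. In particular it is smooth with irreducible fibres.

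The set $\mathcal N\cap\mathcal S$ is the preimage of the nilpotent pairs, so each of its irreducible components is a preimage under $\operatorname{gr}$. The set $SS(F)\cap\mathcal O$ is a union of such components. It therefore equals $\operatorname{gr}^{-1}(\mathcal N')$ for some nonempty reduced closed substack $\mathcal N'$ of the image.

Choose a smooth point $((E',\phi'),(E'',\phi''))$ of $\mathcal N'$. In the chart above, $\xi_0=\phi'\oplus\phi''$ is a smooth, $\mathbb C^*$-fixed point of $SS(F)$. Its tangent space $T$ is an invariant Lagrangian subspace. The weight zero part $T_0$ is Lagrangian in $T_{\xi_0}(T^*V_0)$. Choose $\psi$ with $d\psi(0)=\xi_0$ and with the graph of $d\psi$ transverse to $T_0$.

The moment map of the flow is a quadratic form in the coordinates of nonzero weight. It vanishes on $SS(F)$, hence on $T$. On the graph of $d\Psi$ it equals $2|v_+|^2+2|v_-|^2$. So any vector of $T$ tangent to this graph has weight zero, and is then zero by the choice of $\psi$.

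Thus the graph of $d\Psi$ is transverse to $SS(F)$ at $\xi_0$. Hence $(\Gamma_{\Psi\ge0}F)_0$ is a shift of the microstalk of $F$ at a smooth point of its microsupport, which is nonzero [KS, §7.5]. By Lemma 5.2, $\mathrm{CT}_{a,e}F\neq0$. ∎

## 6. Windows as orthogonals

For $\Gamma=GL_n$, $P$ or $L$, put $\mathcal V_\Gamma=\Gamma^{2g}/\Gamma$. Let $\mathrm{Loc}_\Gamma\to\mathcal V_\Gamma$ be the derived stack cut out by the equation $\prod[A_i,B_i]=1$ in $\Gamma$. We write $\mathrm{Loc}=\mathrm{Loc}_{GL_n}$, and also write $\iota$ for the map $\mathrm{Loc}\to\mathcal V$.

The maps $\mathrm{Loc}_L\xleftarrow{q}\mathrm{Loc}_P\xrightarrow{p}\mathrm{Loc}$ define $\mathrm{Eis}^{\mathrm{sp}}_a=p_*q^*$. Since $q$ is quasi-smooth and $p$ is proper, this functor preserves coherent complexes and has bounded amplitude. In this section, *weight* refers to the centre of $GL_a\subset L$. The nilradical $\mathfrak u$ of $\operatorname{Lie}P$ has dimension $ab$ and weight $1$.

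**Lemma 6.1.** *For $\mathcal F\in D^b\mathrm{Coh}(\mathrm{Loc})$ and $w_0\in\mathbb R$, the following are equivalent.*

*(i) $\operatorname{Hom}(\mathcal F,\mathrm{Eis}^{\mathrm{sp}}_aB)=0$ for every coherent complex $B$ with nilpotent singular support and weights less than $w_0$.*

*(ii) All weights of $(\iota_*\mathcal F)|_{\mathcal V_L}$ are at least $w_0-ab$.*

*Proof.* Let $\tilde p:\mathcal V_P\to\mathcal V$ be the natural map. For a finite-dimensional representation $N$ of $L$, put
$$c(N)=\operatorname{Hom}\big(\mathcal F,\mathrm{Eis}^{\mathrm{sp}}_a(\mathcal O\otimes N)\big),\qquad \tilde c(N)=\operatorname{Hom}\big(\iota_*\mathcal F,\tilde p_*(\mathcal O\otimes N)\big).$$
We compare (i) and (ii) with two further conditions:

(i′) $c(N)=0$ for all $N$ of weight less than $w_0$;

(ii′) $\tilde c(N)=0$ for all $N$ of weight less than $w_0-ab$.

*Equivalence of (i) and (i′).* Perfect complexes have nilpotent singular support, so (i) implies (i′). Conversely, let $B$ be coherent of weight $w<w_0$. The dualizing complex of $\mathrm{Loc}_L$ is a shift of $\mathcal O$. Take a finite stage of a free resolution of the Serre dual of $B$, and dualize it.

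This gives a map $B\to B'$, where $B'$ is a finite extension of shifts of objects $\mathcal O\otimes N$ of weight $w$. Its fibre can be placed in arbitrarily high cohomological degrees. Since $\mathrm{Eis}^{\mathrm{sp}}_a$ has bounded amplitude, (i′) implies the vanishing in (i) in each fixed degree.

*Equivalence of (i′) and (ii′).* The derived fibre of $P\to GL_n$ over $1$ has cohomology sheaves
$$\Lambda^j(\mathfrak{gl}_n/\operatorname{Lie}P)^*=\Lambda^j\mathfrak u$$
in degrees $-j$. Pull its Postnikov filtration back along the commutator map $P^{2g}\to P$. Now use base change and $\iota^!=\iota^*[-n^2]$. We find that $\tilde c(N)[n^2]$ has a filtration with graded pieces
$$c(N\otimes\Lambda^j\mathfrak u)[j],\qquad 0\le j\le ab,$$
in which the piece $j=ab$ is a subobject. So (i′) implies (ii′).

Assume (ii′), and let $N'$ have weight less than $w_0$. Write $N'=N\otimes\det\mathfrak u$, so that $\tilde c(N)=0$. Then $c(N')$ is a finite extension of the complexes
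$$c(N\otimes\Lambda^j\mathfrak u)[j-ab-1],\qquad j<ab.$$
All these representations have weight less than $w_0$, and every shift raises degrees by at least $2$. The complexes $c(N')$ have a common lower bound on their cohomological degrees. We have just shown that any such bound can be raised by $2$. So they all vanish.

*Equivalence of (ii′) and (ii).* We have $\tilde c(N)=\operatorname{Hom}(\mathcal G,\mathcal O\otimes N)$ on $\mathcal V_P$, where $\mathcal G=\tilde p^*\iota_*\mathcal F$ is perfect. By the weight decomposition of [HL, §3], $\mathcal G$ has a finite filtration whose graded pieces are the pullbacks of the weight components $\mathcal G_w$ of $\mathcal G|_{\mathcal V_L}$. Moreover, pullback is fully faithful in each weight, and there are no maps from higher to lower weight. So (ii) implies (ii′).

Conversely, let $w$ be the lowest weight that occurs. For $N$ of weight $w$, we get $\tilde c(N)=\operatorname{Hom}_{\mathcal V_L}(\mathcal G_w,\mathcal O\otimes N)$. This is nonzero for some $N$, because $L^{2g}$ is affine and $L$ is reductive. So (ii′) implies (ii). ∎

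## 7. Proof of Theorem A

### 7.1. The input from geometric Langlands

Fix a square root of $\omega$, which trivializes the half-twist in [GLC]. We use the following results, for $GL_n$ and its Levi subgroups.

**(L1)** There is an equivalence
$$\mathbb L:\mathrm{Sh}_{\mathcal N}(\mathrm{Bun}_{GL_n})\simeq\mathrm{IndCoh}_{\mathcal N}(\mathrm{Loc}).$$
It is linear over $\mathrm{QCoh}(\mathrm{Loc})$, which acts on the left through Hecke functors [NY]. Degree $d$ corresponds to central weight $-d$. See [GLC, I and V].

**(L2)** Under $\mathbb L$, the ind-constructible sheaves correspond to the objects supported set-theoretically over closed points of $\operatorname{Spec}R$. These objects are called *restricted*. They are generated under colimits by constructible sheaves with nilpotent microsupport. See [GLC, I] and [AGKRRV, §§16.4, 18.3].

**(L3)** Eisenstein series preserve restricted objects. On these objects, $\mathbb L$ intertwines $\mathrm{Eis}$ with $\mathrm{Eis}^{\mathrm{sp}}$, up to a shift, after the $\rho_P(\omega)$-translation
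$$(E',E'')\mapsto(E'\otimes\omega^{b/2},\ E''\otimes\omega^{-a/2}).$$
This is [GLC, III, §14], transported by the Riemann–Hilbert identification of the restricted de Rham and Betti equivalences in [GLC, I].

Thus $\mathrm{Eis}_{a,e}$ corresponds to $\mathrm{Eis}^{\mathrm{sp}}_a$ on objects of weight $-e-(g-1)ab$. The pair $(a,e)$ is destabilizing exactly when this weight is less than
$$w_a=-\frac{ad}{n}-(g-1)ab .$$
The signs agree with the Whittaker normalization. The first Whittaker coefficient of $\mathrm{Eis}_{a,e}$ vanishes for $e>-(g-1)ab$, and global sections of $\mathrm{Eis}^{\mathrm{sp}}_a$ vanish in negative weights. The other common convention differs by dualizing local systems.

### 7.2. Removing the centre

Since $n$ and $d$ are coprime, $\mathrm{Bun}\simeq\mathcal B\times B\mathbb G_m$. Since commutators have determinant one, $\mathrm{Loc}\simeq\mathcal L\times\operatorname{Spec}k[\eta]$, with $\eta$ in degree $-1$. Nilpotent matrices have trace zero, so
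$$\mathrm{IndCoh}_{\mathcal N}(\mathrm{Loc})=\mathrm{IndCoh}_{\mathcal N}(\mathcal L)\otimes k[\eta]\text{-mod}.$$

Geometric class field theory identifies $\mathrm{QCoh}(\mathrm{Loc}_{GL_1})$ with local systems on the Picard stack, under convolution. The Hecke functors for powers of the determinant are twists by line bundles. So the action of $\mathrm{QCoh}(\mathrm{Loc}_{GL_1})$ in (L1), through $\det^*$, is induced by the action of the Picard stack on bundles.

Base change (L1) from $\mathrm{Loc}_{GL_1}$ to its classical truncation. On the automorphic side, this replaces the Picard stack by the Picard scheme. It removes the factors $B\mathbb G_m$ and $k[\eta]$, and gives
$$\mathcal D:=\mathrm{Sh}_{\mathcal N}(\mathcal B)\simeq\mathrm{IndCoh}_{\mathcal N}(\mathcal L)_{-d}.\tag{7.1}$$
Under this equivalence, $\pi^*$ is $\mathcal E\mapsto\mathcal E\boxtimes k$, and its left adjoint $\pi_\sharp$ is $-\otimes_{k[\eta]}k$. From now on we identify the two sides of (L1) and of (7.1).

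### 7.3. Reduction to restricted objects

Choose algebra generators $f_1,\dots,f_m$ of $R$. For $z\in\mathbb C^m$ put $\mathrm{Kos}_z=\bigotimes_i\operatorname{cone}(f_i-z_i)$. For any object $T$, the object $T\otimes\mathrm{Kos}_z$ is restricted, and it is a finite extension of shifts of $T$. The same construction applies to Levi subgroups.

**Lemma 7.1.** *Let $\Theta$ be an exact $\mathbb C$-linear functor to complexes of vector spaces. If $H^*\Theta(T)$ is nonzero and of countable dimension, then $\Theta(T\otimes\mathrm{Kos}_z)\ne0$ for some $z$.*

*Proof.* If $f_1-z_1$ acted invertibly on $H^*\Theta(T)$ for every $z_1\in\mathbb C$, this space would be a vector space over the field of rational functions in one variable. It would then have uncountable dimension. So some cone of $f_1-z_1$ has nonzero cohomology, still of countable dimension. Repeat with $f_2,\dots,f_m$. ∎

### 7.4. The image of the Fukaya category

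The functor $\ell$ is fully faithful, and both $\ell$ and $\operatorname{res}$ preserve colimits. So $\ell$ identifies $\mathcal W(M)^{\mathrm{op}}$ with the compact objects of $\mathcal D$ that lie in $\operatorname{im}\ell={}^\perp\ker\operatorname{res}$.

By [AG], the compact objects of $\mathcal D$ are the coherent complexes on $\mathcal L$ of central weight $-d$ with nilpotent singular support. Let $\mathcal E$ be one of them, and put $\widetilde{\mathcal E}=\mathcal E\boxtimes k[\eta]$. Then $\widetilde{\mathcal E}$ is compact on $\mathrm{Loc}$, and $\pi_\sharp\widetilde{\mathcal E}=\mathcal E$. We show that the following are equivalent.

1. $\mathcal E\in\operatorname{im}\ell$.
2. $\operatorname{Hom}(\widetilde{\mathcal E},T)=0$ for all restricted $T\in\mathcal K$.
3. $\operatorname{Hom}(\widetilde{\mathcal E},\mathrm{Eis}_{a,e}B)=0$ for all destabilizing $(a,e)$ and all restricted $B$.
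4. $\operatorname{Hom}(\widetilde{\mathcal E},\mathrm{Eis}^{\mathrm{sp}}_aB)=0$ for all $a$ and all coherent $B$ with nilpotent singular support and weights less than $w_a$.
5. $\mathcal E\in\mathbb T_{-d}$.

**(1) implies (2).** Let $T\in\mathcal K$. The object $\pi^*\pi_\sharp T=T\otimes_{k[\eta]}k$ is a colimit of shifts of $T$, so $\pi_\sharp T\in\ker\operatorname{res}$. Hence
$$\operatorname{Hom}(\widetilde{\mathcal E},\pi^*\pi_\sharp T)=\operatorname{Hom}(\mathcal E,\pi_\sharp T)=0.$$
Since $k[\eta]$ is an extension of $k$ and $k[1]$, the object $T$ is an extension of two shifts of $\pi^*\pi_\sharp T$. So (2) holds.

**(2) implies (1).** Let $\mathcal E'\in\ker\operatorname{res}$ be the cone of $\ell\operatorname{res}\mathcal E\to\mathcal E$. Let $\mathcal G$ be a compact generator of $\operatorname{im}\ell$. Then
$$\ell\operatorname{res}\mathcal E=\operatorname{Hom}(\mathcal G,\mathcal E)\otimes_{\operatorname{End}\mathcal G}\mathcal G .$$
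Ext groups between coherent complexes on $\mathcal L$ have countable dimension. So $\operatorname{Ext}^*(\mathcal F,\mathcal E')$ has countable dimension for every compact $\mathcal F$.

Suppose that $\mathcal E'\ne0$. By Lemma 7.1, some $T=\mathcal E'\otimes\mathrm{Kos}_z$ is nonzero. The object $\pi^*T$ is restricted and lies in $\mathcal K$, so (2) gives $\operatorname{Hom}(\mathcal E,T)=0$. Since $T\in\ker\operatorname{res}$, it follows that $\operatorname{Hom}(\mathcal E',T)=0$. But $T$ is a finite extension of shifts of $\mathcal E'$. So $\operatorname{Hom}(T,T)=0$, a contradiction.

**(2) is equivalent to (3).** Since $\widetilde{\mathcal E}$ is compact, it suffices to prove:

**(7.2)** The objects $\mathrm{Eis}_{a,e}B$ in (3) generate the restricted part of $\mathcal K$ under colimits.

They belong to it by (L3) and Proposition 5.1(a). Let $T\in\mathcal K$ be restricted and right orthogonal to all of them. By (L2) and Proposition 5.1(b), each $\mathrm{CT}_{a,e}T$ is restricted. By adjunction it vanishes for all destabilizing $(a,e)$. By Proposition 5.1(c), $T=0$. This proves (7.2).

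**(3) is equivalent to (4).** By (L3), condition (3) is condition (4) with restricted objects $B$ in place of coherent ones. The coherent objects generate $\mathrm{IndCoh}_{\mathcal N}(\mathrm{Loc}_L)$ in each weight, so (4) implies (3). For the converse, apply Lemma 7.1 to $\Theta=\operatorname{Hom}(\widetilde{\mathcal E},\mathrm{Eis}^{\mathrm{sp}}_a(-))$ and a coherent $B$.

**(4) is equivalent to (5).** We have $\iota_*\widetilde{\mathcal E}=\iota_*\mathcal E\oplus\iota_*\mathcal E[1]$. By Lemma 6.1, condition (4) says that, for every $a$, the weights of $(\iota_*\mathcal E)|_{\mathcal V_L}$ are at least
$$w_a-ab=-\frac{ad}{n}-gab.$$
The weights for scaling $\sigma'$ and for scaling $\sigma''$ add up to $-d$. So the lower bound for $(b,a)$ is equivalent to the upper bound $-ad/n+gab$ for $(a,b)$. These are the conditions defining $\mathbb T_{-d}$.

We have shown that $\mathcal W(M)^{\mathrm{op}}\simeq\mathbb T_{-d}$. Serre duality on $\mathcal L$ preserves singular support [AG] and commutes with $\iota_*$. It negates weights, since the canonical bundle of $\mathcal V$ is trivial. So $\mathbb T_{-d}^{\mathrm{op}}\simeq\mathbb T_d$, and Theorem A follows. ∎

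### 7.5. Proof of the Corollary

The wrapped category of a Weinstein manifold is smooth and Calabi–Yau [Ga], so $\mathbb T_d$ is too. The category $\mathbb T_d$ is $R$-linear. Each Ext group in it is the space of invariants of a finitely generated equivariant module, hence is finitely generated over $R$.

Let $f$ vanish on the reducible locus. For compact $\mathcal E\in\mathcal D$, let $\mathcal E'$ be the cone considered above. By (7.2) and (L3), inverting $f$ kills every restricted object of $\mathcal K$. Hence $\mathcal E'[f^{-1}]\otimes\mathrm{Kos}_z=0$ for all $z$. By Lemma 7.1, $\mathcal E'[f^{-1}]=0$.

Therefore
$$\operatorname{Ind}(\mathbb T_{-d})[f^{-1}]=\mathcal D[f^{-1}]=\mathrm{QCoh}(\mathcal L|_{f\ne0})_{-d},$$
where $\mathcal L|_{f\neq0}$ is a $\mathbb G_m$-gerbe over the smooth variety $\operatorname{Spec}R[f^{-1}]$. Replacing $d$ by $-d$ and taking compact objects gives the last assertion. ∎
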